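\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BW}{\mathbb{W}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\vpi}{\varpi}
\newcommand{\vp}{\varphi}
\newcommand{\nt}{^{\natural}}
\newcommand{\pair}[2]{\langle #1,\,#2 \rangle}
\newcommand{\bra}[1]{[\![#1]\!]}
\newcommand{\pra}[1]{(\!(#1)\!)}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
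\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{\LARGE\bf Equations of affine Schubert varieties \\[2mm]
and semi-infinite flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the equations of the spherical Schubert varieties in the affine
Grassmannian of a simply-connected simple group. The reducedness conjecture,
which goes back to Finkelberg and Mirkovi\'c, predicts that it is enough to
bound the poles of matrix coefficients. We prove it in types $A$ and $C$ in
every characteristic, and we show that it fails in every other type.
We also find the missing equations in all types (except $G_{2}$ in
characteristic $2$ or $3$): they bound the poles of finitely many differential
polynomials. As an application, we extend to all characteristics Weyman's
theorem on the equations of conjugacy classes of matrices. The proofs read the
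leading term of a differential polynomial as a section of a line bundle on a
product of two semi-infinite flag manifolds.
\end{abstract}

\section{Introduction.}
\label{sec:intro}

Let $\Gr=G\pra{z}/G\bra{z}$ be the affine Grassmannian of a simply-connected
simple algebraic group $G$ over an algebraically closed field $\kk$.
The closures of the $G\bra{z}$-orbits in $\Gr$ are the spherical Schubert
varieties. They carry the geometric Satake correspondence, and they model
singularities of Shimura varieties. They are defined as reduced closures, so
the definition tells us neither their equations nor their points over a
non-reduced ring. Finkelberg and Mirkovi\'c \cite{FM} described them by
bounding the pole of a loop in each representation of $G$. This gives the
right set of points, and the \emph{reducedness conjecture} asserts that it
gives the right scheme (see \cite{KMW}).

Kamnitzer, Muthiah, and Weekes \cite{KMW} proved special cases, and linked the
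conjecture to the one of Kamnitzer-Webster-Weekes-Yacobi \cite{KWWY} on slices
and truncated shifted Yangians. Together with Yacobi \cite{KMWY}, they then
settled type $A$ in characteristic zero. Their proof relies on Weyman's theorem
\cite{Wey} on the equations of nilpotent conjugacy classes, which answered in
characteristic zero a problem of De Concini-Procesi \cite{DP} and Tanisaki
\cite{Tan}. In positive characteristic, Muthiah, Weekes, and Yacobi
\cite{MWY1,MWY2} treated particular families in type $A$. In the opposite
direction, Besson, Hong, and Yu \cite{BHY} found counterexamples for
exceptional groups by computing tangent spaces at the base point. As far as we
know, the conjecture has remained undecided for the symplectic and spin groups,
and in type $A$ in positive characteristic, and no corrected equations have
been available.

Our approach comes from the work of Kato, Naito, and Sagaki \cite{KNS} on the
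semi-infinite flag manifold $\mathbf{Q}_{G}$. They identify its homogeneous
coordinate ring with the sum $\bigoplus_{\nu}\BW(\nu)^{\ast}$ of the dual global
Weyl modules. This ring is generated by its fundamental components, because
$\BW(\nu+\nu')$ embeds in $\BW(\nu)\otimes\BW(\nu')$ (see also \cite{Kat});
their standard monomial theory is the crystal form of this embedding. Outside
types $A$ and $C$, the fundamental components contain more than the
Drinfeld-Pl\"ucker coordinates. We show that a two-sided version of this ring
governs all spherical Schubert varieties at once. Its generators give their
equations, and the extra generators are exactly what the conjecture overlooks.

To state the results, let $\vpi_{i}$ and $\alpha_{i}^{\vee}$, $i\in I$, be the
fundamental weights and the simple coroots, and let $\lambda$ be a dominant
element of the coroot lattice. We work in the loop group. Let
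$Y_{\lambda}\subset G\pra{z}$ be the reduced closure of
$G\bra{z}\,z^{-\lambda}\,G\bra{z}$. For a commutative $\kk$-algebra $R$, let
$Y_{\lambda}^{\mathrm{FM}}(R)$ be the set of $g\in G(R\pra{z})$ with the
following property: for every dominant weight $\nu$ and every
finite-dimensional representation of $G$ whose weights are $\le\nu$, the matrix
entries of $g$ lie in $z^{-\pair{\nu}{\lambda}}R\bra{z}$. The conjecture says
that the scheme $Y_{\lambda}^{\mathrm{FM}}$ is reduced, that is, equal to
$Y_{\lambda}$. We decide it for every $G$.

\begin{ithm}[$\doteq$ Theorems~\ref{thm:AC} and \ref{thm:fail}] \label{ithm:FM}
Let $\kk$ have arbitrary characteristic.
\begin{enumerate}
\item[\rm(1)] If $G=SL_{n+1}$ or $Sp_{2n}$, then $Y_{\lambda}^{\mathrm{FM}}$ is
reduced for every $\lambda$. Moreover, $g\in G(R\pra{z})$ lies in
$Y_{\lambda}(R)$ if and only if its $i\times i$ minors lie in
$z^{-\pair{\vpi_{i}}{\lambda}}R\bra{z}$ for $1\le i\le n$.
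\item[\rm(2)] For every other $G$, the scheme $Y_{\lambda}^{\mathrm{FM}}$ is
non-reduced whenever $\lambda-\sum_{i\in I}\alpha_{i}^{\vee}$ is dominant.
\end{enumerate}
\end{ithm}

Part (2) comes from a simple observation: the pole of $g'g^{-1}$ is bounded on
$Y_{\lambda}$, and this bound does not follow from the bounds on $g$. So we
allow \emph{differential polynomials}, that is, polynomials $\Phi$ in
$z^{\pm1}$, the matrix entries of $g$, and their divided derivatives. We write
$\Phi[g]\in R\pra{z}$ for the value of $\Phi$ at $g$. Let $d_{i}$ be the
dimension of the local Weyl module of highest weight $\vpi_{i}$ over the
current algebra.

\begin{ithm}[$\doteq$ Theorem~\ref{thm:main} and Proposition~\ref{prop:exist}]
\label{ithm:main}
Let $G$ be of any type, with $\operatorname{char}\kk\ne2,3$ in type $G_{2}$.
For every $\lambda$ there are sets $\Sigma_{i}$, $i\in I$, each consisting of
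$d_{i}^{2}$ differential polynomials of leading weight $\vpi_{i}$, such that
\begin{equation*}
Y_{\lambda}(R)=\bigl\{g\in G(R\pra{z}) \mid
\Phi[g]\in R\bra{z} \text{\rm\ for all $i\in I$ and $\Phi\in\Sigma_{i}$}\bigr\}
\end{equation*}
for all $R$. If $\lambda$ is far enough from the walls, the elements of
$\Sigma_{i}$ can be taken of the form $z^{\pair{\vpi_{i}}{\lambda}}\vp$,
where the $\vp$ do not involve $z$ and do not depend on $\lambda$.
\end{ithm}

The sets $\Sigma_{i}$ are characterized by their leading terms
(Definition~\ref{dfn:system}), and they are constructed by finite-dimensional
linear algebra. We have closed formulas for them in types $A$ and $C$, and, in
characteristic zero, in types $B_{3}$, $D_{4}$, and $G_{2}$
(Corollary~\ref{cor:adjoint}); we do not give closed formulas in the other
types. Since we make no use of Weyman's theorem, we can reverse the implication
in \cite{KMWY} and remove the assumption on the characteristic.

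\begin{ithm}[$\doteq$ Theorem~\ref{thm:conj}] \label{ithm:conj}
Let $X_{0}$ be an $n\times n$ matrix over $\kk$, in any characteristic, and let
$p_{i}(z)$ be the monic greatest common divisor of the $i\times i$ minors of
$z-X_{0}$. The prime ideal of the closure of the conjugacy class of $X_{0}$ is
generated by the conditions that $p_{i}(z)$ divide the $i\times i$ minors of
$z-X$, for $1\le i\le n$.
\end{ithm}

Here is the idea of the proofs. Let $\CB_{\lambda}$ be the algebra of all
differential polynomials that have no pole on
$G\bra{z}\,z^{-\lambda}\,G\bra{z}$. It is almost formal that
$\CB_{\lambda}/z\CB_{\lambda}$ is the coordinate ring of $Y_{\lambda}$. The
problem is thus to find generators of $\CB_{\lambda}$ as a differential
algebra. The leading terms of its elements lie in a ring $A[z]$ that does not
depend on $\lambda$, where $A$ is the two-sided version of the coordinate ring
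of $\mathbf{Q}_{G}$. The ring $A$ is generated in fundamental weights, and
straightening does the rest. The passage to leading terms is the horospherical
contraction of Popov and Vinberg \cite{Pop,Vin}, which was studied for
$G\bra{z}$ by Feigin, Khoroshkin, and Makedonskyi \cite{FKM}. Related
straightening laws for arcs of matrices are due to Linshaw and Song \cite{LS}.

Section~\ref{sec:setting} fixes the notation and states the facts on Weyl
modules that we quote. Section~\ref{sec:lead} introduces the ring $A$ and states
its two main properties, whose proofs occupy Sections~\ref{sec:prf-gen} and
\ref{sec:prf-lift}. We prove Theorem~\ref{ithm:main} in Section~\ref{sec:eq},
and Theorems~\ref{ithm:FM} and \ref{ithm:conj} in Section~\ref{sec:FM}.
The appendix matches our description of Weyl modules with the one in the
literature.

\section{Algebraic setting.}
\label{sec:setting}

\subsection{Loop groups and Schubert varieties.}
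\label{subsec:loop}

Fix a maximal torus $T\subset G$ and opposite Borel subgroups $B=TN$ and
$B^{-}=TN^{-}$. Let $\Fg$ be the Lie algebra of $G$, $\theta$ the highest root,
and $\rho^{\vee}$ half the sum of the positive coroots. For a root $\alpha$,
let $x_{\alpha}(\cdot)$ be the root subgroup and $X_{\alpha}\in\Fg$ its tangent
vector. Let $P$ be the weight lattice, with its dominance order $\le$, and
$P^{+}$ the set of dominant weights. Throughout, $\lambda$ is a dominant element
of the coroot lattice, and we set
\begin{equation*}
m_{i}:=\pair{\vpi_{i}}{\lambda}, \qquad
\nu_{i}:=\pair{\nu}{\alpha_{i}^{\vee}} \quad\text{for $\nu\in P$}.
\end{equation*}
We count $B_{2}$ as $C_{2}$, and $D_{3}$ as $A_{3}$. Except in
Theorem~\ref{thm:fail}, we assume $\operatorname{char}\kk\ne2,3$ if $G$ is of
type $G_{2}$.

We use the following standard facts (see \cite{Zhu}). The ind-scheme $G\pra{z}$
is the union of the affine schemes on which the entries of a fixed faithful
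representation have bounded poles. The map $G\pra{z}\to\Gr$ is a torsor under
the pro-smooth group $G\bra{z}$, so a closed subscheme of $\Gr$ is reduced if
and only if its preimage is. Hence $Y_{\lambda}$ is the preimage of a spherical
Schubert variety, namely the one labeled by the dominant conjugate of
$-\lambda$. The double coset of $z^{-\lambda'}$, for $\lambda'$ dominant, lies in
$Y_{\lambda}$ if and only if $\pair{\vpi_{i}}{\lambda'}\le m_{i}$ for all $i$.
Therefore $Y_{\lambda}$ is the reduced subscheme of
$Y_{\lambda}^{\mathrm{FM}}$. In characteristic zero, complete reducibility shows
that our definition of $Y_{\lambda}^{\mathrm{FM}}$ agrees with the usual one,
which uses only irreducible representations.

\subsection{Differential polynomials.}
\label{subsec:diff}

Let $t$ be a second variable, and set
\begin{equation*}
K:=G\bra{t}, \qquad D:=\kk[K].
\end{equation*}
The rings $D$ and $D\otimes D=\kk[K\times K]$ are domains. They are graded by
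the dilation of $t$, and ``degree'' always refers to this grading. All the
subgroups of $K$ used below are inverse limits of smooth groups. Thus an
identity between functions on them can be checked on $\kk$-points, and then
holds on $R$-points.

A \emph{differential polynomial} is an element $\Phi=\Phi(z;a)$ of
$D[z^{\pm1}]$. Taylor expansion $z\mapsto z+t$ is a ring homomorphism
$R\pra{z}\to R\pra{z}\bra{t}$, so for $g\in G(R\pra{z})$ we can put
\begin{equation*}
\Phi[g]:=\Phi\bigl(z;\,g(z+t)\bigr)\in R\pra{z}.
\end{equation*}
Define the divided derivatives $\partial^{(n)}$ on $D[z^{\pm1}]$ by
\begin{equation*}
\Phi\bigl(z+u;\,a(t+u)\bigr)=\sum_{n\ge0}u^{n}\,(\partial^{(n)}\Phi)(z;a).
\end{equation*}
Then $(\partial^{(n)}\Phi)[g]$ is the $n$-th divided derivative of the Laurent
series $\Phi[g]$. We define $\partial^{(n)}$ on $(D\otimes D)[z^{\pm1}]$ in the
same way, shifting both group variables.

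For $f\in(D\otimes D)[z^{\pm1}]$, define its weight components $f_{\eta}$ by
\begin{equation*}
f(z;\,as,b)=\sum_{\eta\in P}\eta(s)\,f_{\eta}(z;\,a,b), \qquad s\in T,
\end{equation*}
and let $\supp f:=\{\eta\mid f_{\eta}\ne0\}$. We write $\supp f\le\nu$ if every
element of $\supp f$ is $\le\nu$. Taking weight components commutes with
$\partial^{(n)}$. If $\supp f\le\nu$ and $\supp f'\le\nu'$, then
\begin{equation} \label{eq:mult}
\supp(ff')\le\nu+\nu', \qquad (ff')_{\nu+\nu'}=f_{\nu}f'_{\nu'}.
\end{equation}
We apply this notation to $\Phi\in D[z^{\pm1}]$ by viewing it as the function
$\Phi(z;ab)$.

Since $z+t$ is a unit in $\kk[z^{\pm1}]\bra{t}$, we may define
\begin{equation*}
\Phi\nt(z;\,a,b):=\Phi\bigl(z;\,a\,(z+t)^{-\lambda}\,b\bigr)
\in(D\otimes D)[z^{\pm1}].
\end{equation*}
The map $\Phi\mapsto\Phi\nt$ is an injective homomorphism of
$\kk[z^{\pm1}]$-algebras that commutes with each $\partial^{(n)}$. Moreover,
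\begin{equation} \label{eq:natural}
(\Phi\nt)_{\eta}(z;\,a,b)=\Phi_{\eta}\bigl(z;\,a,\,(z+t)^{-\lambda}b\bigr),
\qquad\text{so}\quad \supp\Phi\nt=\supp\Phi.
\end{equation}

Let $\CO_{\lambda}\subset D\otimes D$ be the subalgebra of those $f$ for which
$f(a,b)$, with $a,b\in K(\kk)$, depends only on the loop $a\,t^{-\lambda}b$.

\begin{lem} \label{lem:lowest}
Suppose that $\Phi\nt\in z^{e}f+z^{e+1}(D\otimes D)[z]$, with $e\in\BZ$ and
$f\in D\otimes D$. Then
\begin{equation*}
\Phi\bigl[a(z)z^{-\lambda}b(z)\bigr]\in z^{e}f(a,b)+z^{e+1}R\bra{z}
\qquad\text{\rm for all $a,b\in K(R)$}.
\end{equation*}
In particular, $f\in\CO_{\lambda}$.
\end{lem}

\begin{proof}
The left-hand side equals $\Phi\nt(z;\,a(z+t),b(z+t))$. The elements $a(z+t)$
and $b(z+t)$ lie in $K(R\bra{z})$, and reduce to $a$ and $b$ modulo $z$.
\end{proof}

\subsection{Weyl modules.}
\label{subsec:Weyl}

For $\nu\in P^{+}$, set
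\begin{align*}
S_{\nu}&:=\bigl\{f\in D\mid f(ahn)=\nu(h(0))f(a)
 \text{ for } h\in T\bra{t},\ n\in N\bra{t}\bigr\},\\
S_{\nu}^{-}&:=\bigl\{f\in D\mid f(nhb)=\nu(h(0))f(b)
 \text{ for } h\in T\bra{t},\ n\in N^{-}\bra{t}\bigr\}.
\end{align*}
These graded spaces are exchanged by the transpose anti-automorphism of $G$.
The space $S_{\nu}$ is dual to the local Weyl module of highest weight $\nu$;
see Appendix~\ref{sec:app}. We set $d_{i}:=\dim S_{\vpi_{i}}$.

\begin{thm}[\cite{CL,FL,Nao}; \cite{BMM} in positive characteristic]
\label{thm:dim}
We have $\dim S_{\nu}=\prod_{i\in I}d_{i}^{\,\nu_{i}}<\infty$, and the graded
dimension of $S_{\nu}$ does not depend on $\kk$.
\end{thm}

We also need two well-known values. If $\pair{\vpi_{i}}{\theta^{\vee}}=1$, then
$d_{i}$ is given by Weyl's dimension formula for $\vpi_{i}$. This covers all $i$
in types $A$ and $C$. If $\vpi_{i}=\theta$, then $d_{i}=\dim\Fg+1$.

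Let $\CA_{\nu}$ be the polynomial ring in variables $L_{i,r}$ of degree $r$, for
$i\in I$ and $1\le r\le\nu_{i}$. The next result is the character form of the
Peter-Weyl theorem for current groups. It is not needed for
Theorems~\ref{ithm:FM} and \ref{ithm:conj}.

\begin{thm}[\cite{FKM}; it also follows from the BGG reciprocity of \cite{CI}]
\label{thm:PW}
If $\operatorname{char}\kk=0$, then
$D\cong\bigoplus_{\nu\in P^{+}}S_{\nu}\otimes S_{\nu}^{-}\otimes\CA_{\nu}$
as graded $(G\times G)$-modules, with trivial action on $\CA_{\nu}$.
\end{thm}

\section{Leading terms of differential polynomials.}
\label{sec:lead}

\subsection{The two-sided coordinate ring.}

\begin{dfn}
For $\nu\in P^{+}$, let $A_{\nu}$ be the space of $f\in D\otimes D$ such that
\begin{equation*}
f(an,\,n^{-}b)=f(a,b),\qquad f(ah,b)=f(a,hb),\qquad f(as,b)=\nu(s)f(a,b)
\end{equation*}
for all $n\in N\bra{t}$, $n^{-}\in N^{-}\bra{t}$, $h\in T\bra{t}$, and $s\in T$.
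We set $A:=\bigoplus_{\nu}A_{\nu}$ and
$A_{\nu}^{0}:=S_{\nu}\otimes S_{\nu}^{-}\subset A_{\nu}$.
\end{dfn}

The open orbit in $\mathbf{Q}_{G}$ is $K/(T\cdot N\bra{t})$. Thus an element of
$A_{\nu}$ is a section of a line bundle on a product of two such orbits, on
which the two actions of $T\bra{t}$ agree.

For $f\in A^{0}_{\vpi_{i}}$ and a variable $y$, put
\begin{equation*}
f\{y\}(a,b):=f\bigl(a(y+t),\,b(y+t)\bigr)
=\sum_{n\ge0}y^{n}\,(\partial^{(n)}f)(a,b).
\end{equation*}
This series is unchanged under $(a,b)\mapsto(an,n^{-}b)$, and
\begin{equation} \label{eq:semi}
f\{y\}(ah,b)=\vpi_{i}(h(y))\,f\{y\}(a,b)=f\{y\}(a,hb)
\qquad\text{for $h\in T\bra{t}$}.
\end{equation}
Hence $\partial^{(n)}f\in A_{\vpi_{i}}$ for all $n$. The following is the
two-sided analog of the fact that the coordinate ring of $\mathbf{Q}_{G}$ is
generated in fundamental weights.

\begin{thm} \label{thm:gen}
Let $\nu=\vpi_{i_{1}}+\cdots+\vpi_{i_{p}}$.
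\begin{enumerate}
\item[\rm(1)] The space $A_{\nu}$ is spanned by the products
$\prod_{j=1}^{p}\partial^{(n_{j})}f_{j}$, with $n_{j}\ge0$ and
$f_{j}\in A^{0}_{\vpi_{i_{j}}}$.
\item[\rm(2)] We have $A_{\nu}\cong A_{\nu}^{0}\otimes\CA_{\nu}$ as graded vector
spaces. In characteristic zero, this is an isomorphism of graded
$(G\times G)$-modules.
\end{enumerate}
\end{thm}
\noindent
The proof is postponed to Section~\ref{sec:prf-gen}.

\subsection{Leading terms.}

\begin{lem} \label{lem:symbol}
\mbox{}
\begin{enumerate}
\item[\rm(1)] Let $f\in\CO_{\lambda}$, and let $\nu$ be a maximal element of
$\supp f$. Then $\nu\in P^{+}$ and $f_{\nu}\in A_{\nu}$.
\item[\rm(2)] Let $\Phi\in D[z^{\pm1}]$, and let $\nu$ be a maximal element of
$\supp\Phi$. Then $\nu\in P^{+}$, and both $\Phi_{\nu}$ and $(\Phi\nt)_{\nu}$
lie in $A_{\nu}[z^{\pm1}]$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $M\subset\CO_{\lambda}$ be the span of the translates
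$(a,b)\mapsto f(a'a,bb')$. It is finite-dimensional, and $M^{\ast}$ is a
$K$-bimodule. Let $\delta\in M^{\ast}$ be the evaluation at $(1,1)$, so that
$a\delta b$ is the evaluation at $(a,b)$. These elements span $M^{\ast}$, and
$a\delta b$ depends only on $a\,t^{-\lambda}b$. Since $\lambda$ is dominant, we
have $t^{\lambda}N\bra{t}t^{-\lambda}\subset N\bra{t}$ and
$t^{-\lambda}N^{-}\bra{t}t^{\lambda}\subset N^{-}\bra{t}$. Hence
\begin{equation} \label{eq:delta}
N\bra{t}\,\delta\subset\delta\,N\bra{t},\qquad
\delta\,N^{-}\bra{t}\subset N^{-}\bra{t}\,\delta,\qquad
h\delta=\delta h\quad\text{for $h\in T\bra{t}$}.
\end{equation}
The set $B^{-}\bra{t}N\bra{t}$ is dense in $K$. Using this and \eqref{eq:delta}
on the left, we see that $B^{-}\bra{t}\,\delta\,K$ spans $M^{\ast}$. Doing the
same on the right, we see that $B^{-}\bra{t}\,\delta\,N\bra{t}$ spans
$M^{\ast}$.

Write $\delta=\sum_{\eta}\delta_{\eta}$, with $\delta_{\eta}$ of weight $\eta$
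for the left action of $T$. Then $h\delta_{\eta}=\delta_{\eta}h$ for
$h\in T\bra{t}$, so $\delta_{\eta}$ has weight $\eta$ on the right as well. We
have $f_{\eta}(a,b)=\pair{a\delta_{\eta}b}{f}$, and hence $\delta_{\eta}\ne0$ if
and only if $\eta\in\supp f$. By the previous paragraph, every left or right
weight of $M^{\ast}$ is $\le$ some element of $\supp f$. So $\nu$ is maximal
among the left weights and among the right weights. Therefore $\delta_{\nu}$ is
fixed by $N\bra{t}$ on the left and by $N^{-}\bra{t}$ on the right. This shows
that $\nu$ is dominant and that $f_{\nu}\in A_{\nu}$.

(2) Apply (1), with $0$ in place of $\lambda$, to the coefficient of each power
of $z$ in $\Phi$. This gives $\nu\in P^{+}$ and
$\Phi_{\nu}\in A_{\nu}[z^{\pm1}]$. The space $A_{\nu}$ is stable under
$(a,b)\mapsto(a,hb)$ for $h\in T\bra{t}$, so the assertion on $\Phi\nt$ follows
from \eqref{eq:natural}.
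\end{proof}

Conversely, every element of $A_{\nu}$ is a leading term.

\begin{prop} \label{prop:lift}
For each $\nu\in P^{+}$ and $f\in A_{\nu}$, there is $\vp\in D$ with
$\supp\vp\le\nu$ and $\vp_{\nu}=f$.
\end{prop}
\noindent
The proof is postponed to Section~\ref{sec:prf-lift}.

\section{Equations of affine Schubert varieties.}
\label{sec:eq}

\subsection{Regular differential polynomials.}

We set
\begin{equation*}
\CB_{\lambda}:=\bigl\{\Phi\in D[z^{\pm1}]\mid\Phi\nt\in(D\otimes D)[z]\bigr\}.
\end{equation*}
This is a $\kk[z]$-algebra, stable under all $\partial^{(n)}$. By
Lemma~\ref{lem:lowest}, it consists of those $\Phi$ for which $\Phi[g]$ has no
pole for any $g\in G\bra{z}\,z^{-\lambda}\,G\bra{z}$.

\begin{dfn} \label{dfn:system}
A \emph{$\lambda$-system} is a family of finite subsets
$\Sigma_{i}\subset\CB_{\lambda}$, $i\in I$, such that for each $i$:
\begin{enumerate}
\item[(a)] $\supp\Phi\le\vpi_{i}$ for all $\Phi\in\Sigma_{i}$;
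\item[(b)] the leading terms $(\Phi\nt)_{\vpi_{i}}$, $\Phi\in\Sigma_{i}$, lie in
$A^{0}_{\vpi_{i}}$ and span it.
\end{enumerate}
A \emph{monomial of weight $\nu$} is a product of elements $\partial^{(n)}\Phi$
that has exactly $\nu_{i}$ factors with $\Phi\in\Sigma_{i}$, for each $i$.
\end{dfn}

If $\vp\in D$ satisfies $\supp\vp\le\vpi_{i}$ and
$\vp_{\vpi_{i}}\in A^{0}_{\vpi_{i}}$, then \eqref{eq:natural} gives
\begin{equation} \label{eq:top}
\bigl((z^{m_{i}}\vp)\nt\bigr)_{\vpi_{i}}=\vp_{\vpi_{i}}.
\end{equation}
Also, Theorem~\ref{thm:gen}\,(1) and \eqref{eq:mult} give the following
statement, which uses only the sets $\Sigma_{i}$ with $\nu_{i}>0$:
\begin{equation} \label{eq:ST}
\begin{cases}
\text{for each $f\in A_{\nu}$, some linear combination $\Psi$ of monomials of
weight $\nu$}\\
\text{satisfies $\Psi\in\CB_{\lambda}$, $\supp\Psi\le\nu$, and
$(\Psi\nt)_{\nu}=f$.}
\end{cases}\tag{\sf ST}
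\end{equation}

\begin{thm} \label{thm:main}
Let $(\Sigma_{i})_{i\in I}$ be a $\lambda$-system.
\begin{enumerate}
\item[\rm(1)] The monomials span $\CB_{\lambda}$ over $\kk[z]$.
\item[\rm(2)] For every $\kk$-algebra $R$, an element $g\in G(R\pra{z})$ lies in
$Y_{\lambda}(R)$ if and only if $\Phi[g]\in R\bra{z}$ for all $i\in I$ and
$\Phi\in\Sigma_{i}$. Moreover,
$\kk[Y_{\lambda}]\cong\CB_{\lambda}/z\CB_{\lambda}$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) For $\Phi\in\CB_{\lambda}$, let $\Pi(\Phi)$ be the finite set of dominant
weights that are $\le$ some element of $\supp\Phi$. We use induction on its
size. Suppose that $\Phi\ne0$, and let $\nu$ be maximal in $\supp\Phi$. By
Lemma~\ref{lem:symbol}\,(2) and the definition of $\CB_{\lambda}$, we have
$\nu\in\Pi(\Phi)$ and $(\Phi\nt)_{\nu}\in A_{\nu}[z]$. By \eqref{eq:ST}, there
is a $\kk[z]$-linear combination $\Psi$ of monomials with $\supp\Psi\le\nu$ and
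$(\Psi\nt)_{\nu}=(\Phi\nt)_{\nu}$. Then $\Phi-\Psi\in\CB_{\lambda}$ and
$\Pi(\Phi-\Psi)\subset\Pi(\Phi)\setminus\{\nu\}$, so the induction hypothesis
applies to $\Phi-\Psi$.

(2) Let $Y\subset G\pra{z}$ be the closed sub-ind-scheme defined by the stated
conditions. The ring $R\bra{z}$ is stable under divided derivatives, so (1)
implies that
\begin{equation} \label{eq:allreg}
\Phi[g]\in R\bra{z}\qquad\text{for all $\Phi\in\CB_{\lambda}$ and $g\in Y(R)$}.
\end{equation}
If $\vp\in\kk[G]\subset D$, then $z^{e}\vp\in\CB_{\lambda}$ for some $e\ge0$.
By \eqref{eq:allreg}, the poles of $\vp(g)$ are bounded on $Y$. Hence $Y$ is an
affine scheme, and $\kk[Y]$ is generated by the Laurent coefficients of the
series $\vp(g)$. Again by \eqref{eq:allreg}, we have an algebra homomorphism
\begin{equation*}
\pi:\CB_{\lambda}/z\CB_{\lambda}\longrightarrow\kk[Y],\qquad
\Phi\longmapsto\bigl(g\mapsto\Phi[g]\big|_{z=0}\bigr).
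\end{equation*}
It sends $\partial^{(n)}(z^{e}\vp)$ to the coefficient of $z^{n-e}$ in $\vp(g)$,
and the lower coefficients vanish on $Y$. So $\pi$ is surjective.

By Lemma~\ref{lem:lowest}, the morphism $(a,b)\mapsto a(z)z^{-\lambda}b(z)$ maps
$K\times K$ into $Y$, and the composite
\begin{equation*}
\CB_{\lambda}/z\CB_{\lambda}\stackrel{\pi}{\longrightarrow}\kk[Y]
\longrightarrow D\otimes D
\end{equation*}
is $\Phi\mapsto\Phi\nt|_{z=0}$. This composite is injective, because
$\Phi\nt|_{z=0}=0$ means that $z^{-1}\Phi\in\CB_{\lambda}$. It follows that
$\pi$ is an isomorphism and that $\kk[Y]$ embeds in the domain $D\otimes D$.
Thus $Y$ is reduced, and the double coset of $z^{-\lambda}$ is dense in it.
Therefore $Y=Y_{\lambda}$.
\end{proof}

\subsection{Existence of the equations.}

\begin{prop} \label{prop:exist}
For every $\lambda$ there is a $\lambda$-system with $|\Sigma_{i}|=d_{i}^{2}$.
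Moreover, there are finite sets $\Sigma_{i}^{\circ}\subset D$ and an integer
$n_{0}$, independent of $\lambda$, such that one can take
$\Sigma_{i}=z^{m_{i}}\Sigma_{i}^{\circ}$ whenever
$\pair{\alpha_{j}}{\lambda}\ge n_{0}$ for all simple roots $\alpha_{j}$.
\end{prop}

\begin{proof}
Choose a basis of $A^{0}_{\vpi_{i}}$, and let $\Sigma_{i}^{\circ}\subset D$
consist of lifts of its elements as in Proposition~\ref{prop:lift}. By
\eqref{eq:top}, the set $z^{m_{i}}\Sigma_{i}^{\circ}$ satisfies (a) and (b).
We must correct its elements so that they lie in $\CB_{\lambda}$.

We use induction on $\pair{\vpi_{i}}{\rho^{\vee}}$. If $\nu<\vpi_{i}$ is dominant
and $\nu_{j}>0$, then
$\pair{\vpi_{j}}{\rho^{\vee}}\le\pair{\nu}{\rho^{\vee}}
<\pair{\vpi_{i}}{\rho^{\vee}}$.
Hence \eqref{eq:ST} is already available for all dominant $\nu<\vpi_{i}$.

Let $\Phi\in D[z^{\pm1}]$ satisfy $\supp\Phi\le\vpi_{i}$ and
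$(\Phi\nt)_{\vpi_{i}}\in A^{0}_{\vpi_{i}}$. Suppose that $\Phi\nt$ has a pole of
order $e>0$, and let $f$ be the coefficient of $z^{-e}$. Then
$f\in\CO_{\lambda}$ by Lemma~\ref{lem:lowest}, and every element of $\supp f$ is
$<\vpi_{i}$. Let $\nu$ be maximal in $\supp f$. By Lemma~\ref{lem:symbol}\,(1)
and \eqref{eq:ST}, there is $\Psi_{1}\in\CB_{\lambda}$ with
$\supp\Psi_{1}\le\nu$ and $(\Psi_{1}\nt)_{\nu}=f_{\nu}$. The difference
$f-\Psi_{1}\nt|_{z=0}$ again lies in $\CO_{\lambda}$, so we can repeat this
step. The process stops, as in the proof of Theorem~\ref{thm:main}\,(1). We
obtain $\Psi\in\CB_{\lambda}$ such that $\Psi\nt|_{z=0}=f$ and every element of
$\supp\Psi$ is $<\vpi_{i}$. Replacing $\Phi$ by $\Phi-z^{-e}\Psi$ lowers the
order of the pole, preserves (a), and does not change the leading term. After
at most $e$ such replacements, we reach an element of $\CB_{\lambda}$.

Finally, let $n_{0}$ bound the degrees of all elements of the sets
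$\Sigma_{i}^{\circ}$. For $\vp\in\Sigma_{i}^{\circ}$ and $\eta<\vpi_{i}$, we have
\begin{equation*}
\bigl((z^{m_{i}}\vp)\nt\bigr)_{\eta}(z;\,a,b)
=z^{\pair{\vpi_{i}-\eta}{\lambda}}\,
\vp_{\eta}\bigl(a,\,(1+t/z)^{-\lambda}b\bigr).
\end{equation*}
The last factor is a polynomial in $z^{-1}$ with exponents at most $n_{0}$. If
$\pair{\alpha_{j}}{\lambda}\ge n_{0}$ for all $j$, then
$\pair{\vpi_{i}-\eta}{\lambda}\ge n_{0}$, and no correction is needed.
\end{proof}

\section{The reducedness conjecture.}
\label{sec:FM}

\subsection{Types $A$ and $C$.}

\begin{thm} \label{thm:AC}
Let $G=SL_{n+1}$ or $Sp_{2n}$, in any characteristic. Then
$Y_{\lambda}^{\mathrm{FM}}=Y_{\lambda}$, and $Y_{\lambda}(R)$ is the set of
$g\in G(R\pra{z})$ whose $i\times i$ minors lie in $z^{-m_{i}}R\bra{z}$ for
$1\le i\le n$.
\end{thm}

\begin{proof}
Let $V$ be the defining representation. The weights of $\bigwedge^{i}V$ are
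$\le\vpi_{i}$, and the weight space of $\vpi_{i}$ is a line $\kk v$. Let
$v^{\ast}$ be the weight vector dual to $v$. A minor is a function
$\vp(g)=\pair{\xi}{gx}$ on $G$, where $\xi$ and $x$ run over bases of
$(\bigwedge^{i}V)^{\ast}$ and $\bigwedge^{i}V$. Thus $\supp\vp\le\vpi_{i}$,
$z^{m_{i}}\vp\in\CB_{\lambda}$, and
\begin{equation*}
\vp_{\vpi_{i}}(a,b)=\pair{\xi}{a(0)v}\,\pair{v^{\ast}}{b(0)x}.
\end{equation*}
The functions $a\mapsto\pair{\xi}{av}$ on $G$ are the Pl\"ucker coordinates. In
every characteristic, they span all sections of the corresponding line bundle
on $G/B$ (see \cite{DC} for $Sp_{2n}$), and the dimension of this space is given
by Weyl's formula. By Section~\ref{subsec:Weyl}, they therefore span
$S_{\vpi_{i}}$. By transposition, the second factors span $S^{-}_{\vpi_{i}}$.

In view of \eqref{eq:top}, the minors multiplied by $z^{m_{i}}$ form a
$\lambda$-system. By Theorem~\ref{thm:main}, the conditions on the minors define
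$Y_{\lambda}$. These conditions hold on
$Y_{\lambda}^{\mathrm{FM}}\supset Y_{\lambda}$, so the two schemes coincide.
\end{proof}

\subsection{The other types.}

If $G$ is not of type $A$ or $C$, then $\theta$ is a fundamental weight. Hence
$\gamma:=\sum_{i\in I}\alpha_{i}^{\vee}$ satisfies $\pair{\theta}{\gamma}=1$.

\begin{thm} \label{thm:fail}
Suppose that $G$ is not of type $A$ or $C$; the characteristic is arbitrary.
If $\lambda$ and $\mu:=\lambda-\gamma$ are both dominant, then
$Y_{\lambda}^{\mathrm{FM}}$ is not reduced.
\end{thm}

\begin{proof}
Set $m:=\pair{\theta}{\lambda}=\pair{\theta}{\mu}+1\ge1$. For
$g=a\,z^{-\lambda}b$ with $a,b\in G\bra{z}$, we have
\begin{equation} \label{eq:logder}
g'g^{-1}=a'a^{-1}-z^{-1}\Ad(a)\lambda+\Ad(a\,z^{-\lambda})(b'b^{-1}),
\end{equation}
which has a pole of order at most $m$. As $Y_{\lambda}$ is reduced, the
coefficient of $z^{-m-1}$ in $g'g^{-1}$ vanishes on $Y_{\lambda}(R)$ for every
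$R$.

Now take $R=\kk[\varepsilon]/(\varepsilon^{2})$ and
$g=z^{-\mu}x_{\theta}(\varepsilon z^{-1})$. Consider a representation with
weights $\le\nu$. If $\nu=0$, it is trivial. If $\nu\ne0$, then $g$ acts on it
with a pole of order at most
$\pair{\nu}{\mu}+1\le\pair{\nu}{\lambda}$. So
$g\in Y_{\lambda}^{\mathrm{FM}}(R)$. However,
\begin{equation*}
g'g^{-1}=-z^{-1}\mu-\varepsilon z^{-\pair{\theta}{\mu}-2}X_{\theta}
=-z^{-1}\mu-\varepsilon z^{-m-1}X_{\theta},
\end{equation*}
and hence $g\notin Y_{\lambda}(R)$.
\end{proof}

A small example is the sum of the three minuscule fundamental coweights in type
$D_{4}$, for which $\mu=\theta^{\vee}$. In low rank, we can write down all the
missing equations. Let $(\cdot\,,\cdot)$ be the invariant form on $\Fg$ with
$(X_{\theta},X_{-\theta})=1$.

\begin{cor} \label{cor:adjoint}
Let $\operatorname{char}\kk=0$, and let $G$ be of type $B_{3}$, $D_{4}$, or
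$G_{2}$. Then $Y_{\lambda}$ is the closed subscheme of
$Y_{\lambda}^{\mathrm{FM}}$ on which each of
\begin{equation*}
g'g^{-1},\qquad g^{-1}g',\qquad (g'g^{-1},\,g'g^{-1})
\end{equation*}
has a pole of order at most $m=\pair{\theta}{\lambda}$.
\end{cor}

\begin{proof}
In these types, $\pair{\vpi_{i}}{\theta^{\vee}}=1$ whenever $\vpi_{i}\ne\theta$.
For such $i$, we argue as in Theorem~\ref{thm:AC}, and take for $\Sigma_{i}$ the
matrix entries of the irreducible representation of highest weight $\vpi_{i}$,
multiplied by $z^{m_{i}}$.

Suppose that $\vpi_{i}=\theta$. The coordinates of $\Ad(a)X_{\theta}$ and the
function $(a^{-1}a',X_{\theta})$, taken at $t=0$, are $\dim\Fg+1$ linearly
independent elements of $S_{\theta}$, so they form a basis. Likewise,
$\Ad(b^{-1})X_{-\theta}$ and $(b'b^{-1},X_{-\theta})$ give a basis of
$S^{-}_{\theta}$. Substitute $g=asb$, with $s\in T$, into $\Ad(g)$ and into the
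three expressions in the statement. Only roots and $0$ occur as weights, and
the components of weight $\theta$ are
\begin{gather*}
\Ad(a)X_{\theta}\otimes\Ad(b^{-1})X_{-\theta},\qquad
(b'b^{-1},X_{-\theta})\Ad(a)X_{\theta},\\
(a^{-1}a',X_{\theta})\Ad(b^{-1})X_{-\theta},\qquad
2\,(a^{-1}a',X_{\theta})\,(b'b^{-1},X_{-\theta}).
\end{gather*}
Their coordinates span $A_{\theta}^{0}$.

It remains to bound the poles on the double coset. There are none if
$\lambda=0$. Otherwise $m\ge2$, because a nonzero dominant element of the coroot
lattice is not minuscule. By \eqref{eq:logder}, its analog for $g^{-1}g'$, and
the invariance of the form, all the poles have order at most $\max\{m,2\}=m$.
We thus obtain a $\lambda$-system, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Conjugacy classes of matrices.}

Let $X_{0}\in\Mat_{n}(\kk)$, with $n\ge2$, and define $p_{i}(z)$ as in
Theorem~\ref{ithm:conj}. Let $X$ be the generic $n\times n$ matrix. Divide each
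$i\times i$ minor of $z-X$ by $p_{i}(z)$, for $1\le i\le n$, and let
$J\subset\kk[\Mat_{n}]$ be the ideal generated by the coefficients of the
remainders.

\begin{thm} \label{thm:conj}
In every characteristic, $J$ is the prime ideal of the closure of the conjugacy
class of $X_{0}$.
\end{thm}

\begin{proof}
Let $\mu_{1}\ge\cdots\ge\mu_{n}\ge0$ be the degrees of the invariant factors of
$z-X_{0}$. Then $e_{i}:=\deg p_{i}=\mu_{n}+\cdots+\mu_{n-i+1}$, and the class of
$X_{0}$ has dimension $n^{2}-\sum_{j}(2j-1)\mu_{j}$.

\emph{Step 1.} Suppose that $X_{0}$ is nilpotent, so that $p_{i}=z^{e_{i}}$.
Write $J_{\mu}$ for $J$, and set $Z_{\mu}:=\Spec\kk[\Mat_{n}]/J_{\mu}$. Its
$\kk$-points are the nilpotent matrices whose Jordan type is dominated by $\mu$,
and these form the closure of the class. We must show that $Z_{\mu}$ is reduced.
We use Lusztig's embedding of the nilpotent cone in $\Gr$ \cite{Lus}.

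Take $G=SL_{n}$ and $\lambda=(1-\mu_{n},\dots,1-\mu_{1})$, so that
$m_{i}=i-e_{i}$. By Theorem~\ref{thm:AC}, the map $g\mapsto h=zg$ identifies
$Y_{\lambda}(R)$ with the set of $h\in\Mat_{n}(R\bra{z})$ such that
$\det h=z^{n}$ and the $i\times i$ minors of $h$ are divisible by $z^{e_{i}}$.
The module $R\bra{z}^{n}/hR\bra{z}^{n}$ is killed by $z^{n}$, so it is finitely
presented over $R$, and its formation commutes with base change. Let
$U\subset Y_{\lambda}$ be the open subscheme on which the standard basis
generates it over $R$. The assignment $X\mapsto z-X$ is a morphism
$Z_{\mu}\to U$.

Conversely, let $h\in U(R)$. We can write $z-X=hu$ with $X\in\Mat_{n}(R)$ and
$u\in\Mat_{n}(R\bra{z})$. Then $z^{n}\det u=\det(z-X)$ is a monic polynomial of
degree $n$, so $\det u=1$. Hence $z-X$ satisfies the same divisibility
conditions as $h$, and $X\in Z_{\mu}(R)$. Moreover, $X$ is unique: the cokernel
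of $h$ equals that of $z-X$, so it is free on the standard basis, and $X$ is the
matrix of $z$ on it. We obtain a morphism $U\to Z_{\mu}$ that is left inverse to
$Z_{\mu}\to U$. Thus $\kk[Z_{\mu}]$ embeds in the ring of functions on the
integral scheme $U$, and $J_{\mu}$ is prime.

\emph{Step 2.} Let $X_{0}$ be arbitrary. Write an $i\times i$ minor of $z-X$ as
$\sum_{l}c_{l}z^{l}$, where $c_{l}$ is a form of degree $i-l$ in the entries of
$X$. For $l<e_{i}$, the coefficient of $z^{l}$ in the remainder is $c_{l}$ plus
terms of smaller degree. Hence the associated graded ring of $\kk[\Mat_{n}]/J$,
for the filtration by degree in $X$, is a quotient of the domain
$\kk[Z_{\mu}]$. Its dimension is at least that of the class of $X_{0}$, which
equals $\dim Z_{\mu}$. So the associated graded ring is $\kk[Z_{\mu}]$. It
follows that $J$ is prime, and that its zero set has the dimension of the class
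of $X_{0}$. Since this zero set contains the class, it is the closure of the
class.
\end{proof}

\section{Proof of Theorem~\ref{thm:gen}.}
\label{sec:prf-gen}

We adapt the proof that $\BW(\nu)$ is free over $\CA_{\nu}$ and embeds in a
tensor product of fundamental modules (see \cite{FL,Nao,Kat}): the number of
generators is compared with the rank at a generic point. Set
\begin{equation*}
E:=A^{0}_{\vpi_{i_{1}}}\otimes\cdots\otimes A^{0}_{\vpi_{i_{p}}}.
\end{equation*}
By Theorem~\ref{thm:dim}, we have $\dim E=\dim A_{\nu}^{0}=:d$.

\subsection{The action of $\CA_{\nu}$.}

Define commuting operators $L_{i,r}$ on $A_{\nu}$ by
\begin{equation*}
f\bigl(a\,\alpha_{i}^{\vee}(1+ut),\,b\bigr)=\sum_{r\ge0}u^{r}\,(L_{i,r}f)(a,b).
\end{equation*}
They commute with the action of $G\times G$, and $L_{i,r}$ lowers the degree by
$r$.

We claim that $L_{i,r}=0$ for $r>\nu_{i}$; this is a form of Garland's identity
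\cite{Gar}. Fix $f$ and $b$. Let $M$ be the span of the left translates of
$f(\cdot\,,b)$, and let $v\in M^{\ast}$ be the evaluation at $1$. Then $v$ has
weight $\nu$ and is fixed by $N\bra{t}$. For $\alpha=\alpha_{i}$, a computation
in $SL_{2}$ gives
\begin{equation*}
x_{\alpha}(ut)\,x_{-\alpha}(1)
=x_{-\alpha}\Bigl(\frac{1}{1+ut}\Bigr)\,\alpha^{\vee}(1+ut)\,
 x_{\alpha}\Bigl(\frac{ut}{1+ut}\Bigr).
\end{equation*}
Apply both sides to $v$, and take the components of weight $\nu$. In terms of
divided powers, we get
\begin{equation*}
\alpha^{\vee}(1+ut)\,v
=\sum_{r\ge0}u^{r}\,(X_{\alpha}\otimes t)^{(r)}X_{-\alpha}^{(r)}\,v.
\end{equation*}
Since $X_{-\alpha}^{(r)}v=0$ for $r>\nu_{i}$, the claim follows. Thus
$\CA_{\nu}$ acts on $A_{\nu}$.

The elements $\alpha_{i}^{\vee}(1+ut)$, for $i\in I$ and $u\in\kk$, generate a
dense subgroup of the kernel of $T\bra{t}\to T$. Hence the common kernel of the
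$L_{i,r}$, $r\ge1$, is $A_{\nu}^{0}$. By induction on the degree, each graded
piece of $A_{\nu}$ is finite-dimensional. Let $C$ be the graded dual of
$A_{\nu}$. Its quotient by the images of the $L_{i,r}$ is
$(A_{\nu}^{0})^{\ast}$. By the graded Nakayama lemma, $C$ is generated over
$\CA_{\nu}$ by $d$ homogeneous elements $c_{1},\dots,c_{d}$.

\subsection{The dual of the multiplication.}

Write $\kk[y]=\kk[y_{1},\dots,y_{p}]$. We embed $\CA_{\nu}$ in $\kk[y]$ by
sending $L_{i,r}$ to the $r$-th elementary symmetric polynomial in those $y_{j}$
with $i_{j}=i$. Define
\begin{equation*}
\sigma:C\longrightarrow E^{\ast}[y],\qquad
\sigma(c)(f_{1}\otimes\cdots\otimes f_{p})
:=c\bigl(f_{1}\{y_{1}\}\cdots f_{p}\{y_{p}\}\bigr),
\end{equation*}
where $c$ is applied to each coefficient. The result is a polynomial, because
$c$ vanishes in large degrees. By \eqref{eq:semi}, the map $\sigma$ is
$\CA_{\nu}$-linear.

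We claim that $\sigma(c_{1}),\dots,\sigma(c_{d})$ are linearly independent over
$\kk(y)$. Suppose not. Since $\dim E=d$, there is a nonzero element
\begin{equation*}
\xi(y)=\sum_{l}\xi_{l}(y)\,f_{l,1}\otimes\cdots\otimes f_{l,p}\in E[y]
\end{equation*}
orthogonal to all of them, and hence to $\sigma(C)$. This means that
\begin{equation} \label{eq:xi}
\sum_{l}\xi_{l}(y)\prod_{j=1}^{p}f_{l,j}\bigl(a(y_{j}+t),\,b(y_{j}+t)\bigr)=0
\end{equation}
for all $a,b\in K(\kk)$. For $a,b\in G(\kk[t])$, this is an identity of
polynomials in $y$. Specialize $y$ to a point $w\in\kk^{p}$ with distinct
coordinates such that $\xi(w)\ne0$. Choose $e$ so large that all the $f_{l,j}$
depend only on their arguments modulo $t^{e}$. Since $G$ is simply-connected,
its group of points over a local ring is generated by the root subgroups. By
the Chinese remainder theorem, the map
\begin{equation*}
G(\kk[t])\longrightarrow G\bigl(\kk[t]/(t^{e})\bigr)^{p},\qquad
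a\longmapsto\bigl(a(w_{j}+t)\bigr)_{1\le j\le p},
\end{equation*}
is therefore surjective. So \eqref{eq:xi} says that $\xi(w)$ vanishes as a
function on $(K\times K)^{p}$. This contradiction proves the claim.

By the claim, $C$ is free over $\CA_{\nu}$ on $c_{1},\dots,c_{d}$, and $\sigma$
is injective. Freeness gives part (2); in characteristic zero, we choose the
$c_{l}$ to span a $(G\times G)$-submodule. If $c\in C$ kills all the products
$\prod_{j}\partial^{(n_{j})}f_{j}$, then $\sigma(c)=0$, and hence $c=0$. This
gives part (1). \qed

\section{Proof of Proposition~\ref{prop:lift}.}
\label{sec:prf-lift}

Enumerate $P^{+}$ as $\nu^{1},\nu^{2},\dots$ in a way that refines the dominance
order, and so that the dominant weights $\le\nu$ are $\nu^{1},\dots,\nu^{r}=\nu$.
Let $D_{j}\subset D$ be the space of those $\vp$ such that each element of
$\supp\vp$ is $\le$ one of $\nu^{1},\dots,\nu^{j}$, and set $D_{0}:=0$. By
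Lemma~\ref{lem:symbol}\,(2), the spaces $D_{j}$ exhaust $D$, and
$\vp\mapsto\vp_{\nu^{j}}$ induces an injection of graded $(G\times G)$-modules
\begin{equation} \label{eq:inj}
D_{j}/D_{j-1}\hookrightarrow A_{\nu^{j}}.
\end{equation}
Since $D_{r}=\{\vp\mid\supp\vp\le\nu\}$, it suffices to show that these maps are
surjective.

Suppose first that $\operatorname{char}\kk=0$. Each graded piece of $D$ is the
tensor product of $\kk[G]$ with a finite-dimensional module, so it contains each
irreducible $(G\times G)$-module with finite multiplicity. By
Theorems~\ref{thm:PW} and \ref{thm:gen}\,(2), these multiplicities are the same
for $D$ and for $\bigoplus_{j}A_{\nu^{j}}$. Hence all the maps \eqref{eq:inj} are
bijective.

Now let $\kk$ be arbitrary. Each graded piece of $D_{j}$ is the kernel of a
linear map defined over $\BZ$, so its dimension is at least as large as in
characteristic zero. On the other hand, the graded dimension of each
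$A_{\nu^{j}}$ is independent of $\kk$, by Theorems~\ref{thm:dim} and
\ref{thm:gen}\,(2). Thus, in each degree, the dimension of $D_{j}$ is at least
that of $A_{\nu^{1}}\oplus\cdots\oplus A_{\nu^{j}}$. So the maps \eqref{eq:inj}
are bijective in this case too. \qed

\appendix
\section{Local Weyl modules as spaces of functions.}
\label{sec:app}

Let $\mathcal{U}$ be the hyperalgebra of the current algebra over $\kk$, obtained
from Garland's integral form \cite{Gar}. It is generated by the divided powers
$(X_{\alpha}\otimes t^{r})^{(m)}$, and it is the enveloping algebra in
characteristic zero. The graded local Weyl module $W(\nu)$ is the
$\mathcal{U}$-module generated by a vector $v$ of weight $\nu$, subject to the
following relations: $v$ is killed by the augmentation ideals of the
subalgebras attached to $\operatorname{Lie}(N)[t]$ and
$t\operatorname{Lie}(T)[t]$, and $X_{-\alpha}^{(m)}v=0$ for all $\alpha>0$ and
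$m>\pair{\nu}{\alpha^{\vee}}$.

The results that we quote are these. In characteristic zero, $W(\nu)$ is
finite-dimensional, and
$\dim W(\nu)=\prod_{i}(\dim W(\vpi_{i}))^{\nu_{i}}$ \cite{CL,FL,Nao}. Under our
assumption on type $G_{2}$, the dimension of $W(\nu)$ is independent of $\kk$
\cite{BMM}. We deduce Theorem~\ref{thm:dim} from them.

Let $M\subset S_{\nu}$ be a finite-dimensional subspace stable under left
translations. Then $M^{\ast}$ is a rational $K$-module, and hence a
$\mathcal{U}$-module. It is generated under $K$ by the evaluation at $1$. The
elements $x_{\alpha}(ct^{r})$ generate a dense subgroup of $K$, so this vector
also generates $M^{\ast}$ under $\mathcal{U}$. It satisfies the relations above.
Since $S_{\nu}$ is the union of such subspaces $M$, we get
\begin{equation} \label{eq:upper}
\dim S_{\nu}\le\dim W(\nu).
\end{equation}
In characteristic zero, the finite-dimensional graded module $W(\nu)$ is a
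rational $K$-module. The map $\xi\mapsto(a\mapsto\pair{\xi}{av})$ embeds
$W(\nu)^{\ast}$ in $S_{\nu}$, so equality holds in \eqref{eq:upper}. In general,
each graded piece of $S_{\nu}$ is the kernel of a linear map defined over $\BZ$,
so its dimension is at least as large as in characteristic zero. By
\eqref{eq:upper}, the total dimension is no larger. Hence the dimensions agree
in every degree, and Theorem~\ref{thm:dim} follows.

{\small
\begin{thebibliography}{KMWY}

\bibitem[BHY]{BHY}
M. Besson, J. Hong, and H. Yu, Tangent spaces of spherical Schubert varieties
and counterexamples to the reducedness conjecture, preprint, 2026.

\bibitem[BMM]{BMM}
A. Bianchi, T. Macedo, and A. Moura, On Demazure and local Weyl modules for
affine hyperalgebras, Pacific J. Math. {\bf 274} (2015).

\bibitem[CI]{CI}
V. Chari and B. Ion, BGG reciprocity for current algebras,
Compos. Math. {\bf 151} (2015).

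\bibitem[CL]{CL}
V. Chari and S. Loktev, Weyl, Demazure and fusion modules for the current
algebra of $\mathfrak{sl}_{r+1}$, Adv. Math. {\bf 207} (2006).

\bibitem[DC]{DC}
C. De Concini, Symplectic standard tableaux, Adv. Math. {\bf 34} (1979).

\bibitem[DP]{DP}
C. De Concini and C. Procesi, Symmetric functions, conjugacy classes and the
flag variety, Invent. Math. {\bf 64} (1981).

\bibitem[FKM]{FKM}
E. Feigin, A. Khoroshkin, and I. Makedonskyi, Duality theorems for current
groups, Israel J. Math. {\bf 248} (2022).

\bibitem[FL]{FL}
G. Fourier and P. Littelmann, Weyl modules, Demazure modules, KR-modules,
crystals, fusion products and limit constructions, Adv. Math. {\bf 211} (2007).

\bibitem[FM]{FM}
M. Finkelberg and I. Mirkovi\'c, Semi-infinite flags. I. Case of global curve
$\mathbb{P}^{1}$, Amer. Math. Soc. Transl. Ser. 2, {\bf 194} (1999).

\bibitem[Gar]{Gar}
H. Garland, The arithmetic theory of loop algebras, J. Algebra {\bf 53} (1978).

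\bibitem[Kat]{Kat}
S. Kato, Demazure character formula for semi-infinite flag varieties,
Math. Ann. {\bf 371} (2018).

\bibitem[KMW]{KMW}
J. Kamnitzer, D. Muthiah, and A. Weekes, On a reducedness conjecture for
spherical Schubert varieties and slices in the affine Grassmannian,
Transform. Groups {\bf 23} (2018).

\bibitem[KMWY]{KMWY}
J. Kamnitzer, D. Muthiah, A. Weekes, and O. Yacobi, Reducedness of affine
Grassmannian slices in type A, Proc. Amer. Math. Soc. {\bf 146} (2018).

\bibitem[KNS]{KNS}
S. Kato, S. Naito, and D. Sagaki, Equivariant $K$-theory of semi-infinite flag
manifolds and the Pieri-Chevalley formula, Duke Math. J. {\bf 169} (2020).

\bibitem[KWWY]{KWWY}
J. Kamnitzer, B. Webster, A. Weekes, and O. Yacobi, Yangians and quantizations
of slices in the affine Grassmannian, Algebra Number Theory {\bf 8} (2014).

\bibitem[LS]{LS}
A. Linshaw and B. Song, Standard monomials and invariant theory for arc spaces
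I: general linear group, Commun. Contemp. Math. {\bf 26} (2024).

\bibitem[Lus]{Lus}
G. Lusztig, Green polynomials and singularities of unipotent classes,
Adv. Math. {\bf 42} (1981).

\bibitem[MWY1]{MWY1}
D. Muthiah, A. Weekes, and O. Yacobi, The equations defining affine
Grassmannians in type A and a conjecture of Kreiman, Lakshmibai, Magyar, and
Weyman, Int. Math. Res. Not. (2022).

\bibitem[MWY2]{MWY2}
D. Muthiah, A. Weekes, and O. Yacobi, On a conjecture of Pappas and Rapoport
about the standard local model for $GL_{d}$,
J. Reine Angew. Math. {\bf 772} (2021).

\bibitem[Nao]{Nao}
K. Naoi, Weyl modules, Demazure modules and finite-dimensional representations
of non-simply laced type, Adv. Math. {\bf 229} (2012).

\bibitem[Pop]{Pop}
V. L. Popov, Contraction of the actions of reductive algebraic groups,
Math. USSR Sb. {\bf 58} (1987).

\bibitem[Tan]{Tan}
T. Tanisaki, Defining ideals of the closures of the conjugacy classes and
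representations of the Weyl groups, T\^ohoku Math. J. {\bf 34} (1982).

\bibitem[Vin]{Vin}
E. B. Vinberg, The asymptotic semigroup of a semisimple Lie group, in
Semigroups in Algebra, Geometry and Analysis, de Gruyter, 1995.

\bibitem[Wey]{Wey}
J. Weyman, The equations of conjugacy classes of nilpotent matrices,
Invent. Math. {\bf 98} (1989).

\bibitem[Zhu]{Zhu}
X. Zhu, An introduction to affine Grassmannians and the geometric Satake
equivalence, IAS/Park City Math. Ser. {\bf 24} (2017).

\end{thebibliography}
}

\end{document}
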